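\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,natbib,algorithm,algorithmic}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\var}{\operatorname{var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]

\begin{document}
\title[Perfect simulation for chains of infinite memory]{Perfect simulation for chains of infinite memory: a sharp condition on the continuity rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on chains of infinite order whose kernel may be discontinuous at the pasts that avoid a given string. Let $\delta_k$ be the continuity rate, counted from the last occurrence of this string. The first result is a strictly positive kernel with $\sum_{k\le n}\delta_k^2=O(\log n)$ that has several stationary chains, none of them a finitary coding of an i.i.d.\ sequence. The second is that every non-null kernel with $\sum_{k\le n}\delta_k^2=o(\log n)$, even along a subsequence, has a unique compatible chain, which can be perfectly simulated by such a coding. Earlier conditions on the rate stop at the order $1/k$. Ours allows every rate $o(k^{-1/2})$.
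\end{abstract}
\maketitle

\section{Introduction}

Our aim is to find how slowly the memory of a chain of infinite order may decay if the chain is to be perfectly simulated. We ask for an exact construction of the stationary chain from i.i.d.\ random variables, which commutes with the shift and uses finitely many of them for each symbol.

\citet{CFF} gave such a construction for continuous kernels, by coupling from the past. \citet{GG10} allowed discontinuities at all the pasts that avoid a reference string $w$. They assumed that the continuity rate $1-\alpha_k^w$, counted from the last occurrence of $w$, is summable, and asked whether less would do. \citet{GG13} reached rates $c/k$ with $c$ small. The algorithms of \citet{DP}, \citet{Gar} and \citet{DLL} exploit finer features of the kernel, and \citet{GT} settled the attractive case. We know of no condition on the rate alone that goes beyond the order $1/k$.

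Much more is known about uniqueness. For continuous positive kernels on a finite alphabet, it holds if the rate is square summable \citep{JO} or $o(k^{-1/2})$ \citep{JOP}, and even at rate $c/\sqrt k$ with $c$ small \citep{BCJO}. It can fail for rates in $\ell^p$, for each $p>2$ \citep{BHS}.

Here we show that a non-null kernel with localized rate $\delta_k^w$ can be perfectly simulated as soon as
\begin{equation}\label{main}
\liminf_{n\to\infty}\frac1{\log n}\sum_{k=0}^n(\delta_k^w)^2=0 .
\end{equation}
For rates $k^{-\beta}$, this extends the range of \citet{GG10} from $\beta>1$ to $\beta>1/2$. We also show that the result is sharp: it becomes false if the ratio in \eqref{main} is only assumed to be bounded. We need a stronger positivity assumption than \citet{GG10}, and our algorithm samples whole blocks and reads random variables on both sides of the window. Weak positivity and symbol-by-symbol updating are each shown to be insufficient in the new range.

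Section \ref{notation} fixes the notation. Section \ref{motivation} finds the exact condition on the rate in the setting of \citet{GG10} and explains why another algorithm is needed. The counterexample, Theorem \ref{sharp}, is stated and proved in Section \ref{first}. Section \ref{second} presents the algorithm and Theorem \ref{sim}, whose proof occupies Section \ref{proof}. The last section contains comparisons and open questions.

\section{Notation and definitions}\label{notation}

The alphabet $A$ is countable. A \emph{past} is a sequence $x=\ldots x_{-2}x_{-1}$ of letters, and $x\omega$ is the past $x$ followed by the string $\omega$. A past at time $t$ is indexed by the integers smaller than $t$. Intervals of time are intervals of $\Z$. A \emph{kernel} assigns measurably to each past $x$ a probability $P(\cdot|x)$ on $A$. A chain ${\bf X}=(X_t)_{t\in\Z}$, stationary or not, is \emph{compatible} with $P$ if for every $t$ the law of $X_t$ given $X_{-\infty}^{t-1}$ is $P(\cdot|X_{-\infty}^{t-1})$.

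For probabilities with the same countable support, let $D(p,p')$ be the supremum of $|\log(p/p')|$ on that support. We call $P$ \emph{non-null} if all its values are positive and
\[
\Lambda:=\sup_{x,y}D\big(P(\cdot|x),P(\cdot|y)\big)<\infty .
\]
For finite $A$ this is the usual condition $\inf P>0$.

Fix a nonempty string $w$. If $w$ occurs in $x$, let $m^w(x)$ be the number of symbols after its last occurrence, and write $y\sim_kx$ when $x$ and $y$ share their last $m^w(x)+|w|+k$ symbols. For $k\ge0$, with $x$ ranging over the pasts that contain $w$, put
\[
\alpha_k^w=\inf_x\sum_{a\in A}\inf_{y\sim_kx}P(a|y),\qquad
\delta_k^w=\sup_x\sup_{y\sim_kx}D\big(P(\cdot|x),P(\cdot|y)\big).
\]
The first sequence is that of \citet{GG10}. The second is used for non-null kernels. Neither imposes continuity at the pasts without $w$. For finite $A$,
\begin{equation}\label{compare}
\delta_k^w\le(1-\alpha_k^w)/\inf P .
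\end{equation}

Let ${\bf U}=(U_t)_{t\in\Z}$ be i.i.d.\ and uniform on $[0,1)$. A \emph{finitary coding} of ${\bf U}$ is a chain $X_t=\Phi((U_{t+i})_{i\in\Z})$, with $\Phi$ measurable, such that almost surely $X_0$ is determined by $U_{-r}^r$ for some finite $r$. The letters $c,C$ denote positive constants that may change from line to line.

\section{Motivation}\label{motivation}

\subsection{Without non-nullness}

\citet{GG10} assume only that $\alpha(a):=\inf_xP(a|x)>0$ for the letters $a$ of $w$. Write $\alpha_{-1}=\sum_a\alpha(a)$ and $\alpha_k=\alpha_k^w$. In their algorithm, a value $U_i<\alpha_{-1}$ produces a \emph{spontaneous} symbol, equal to $a$ on an interval of length $\alpha(a)$. If $U_i<\alpha_k$, then $X_i$ can be computed once the past is known up to $k$ symbols before the last $w$. The algorithm stops when it finds a time from which it can compute all the symbols up to the end of the window.

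The right condition here is the one of \citet{CFF}, with no loss in the constant.

\begin{prop}\label{berbee}
Suppose that $\alpha(a)>0$ for the letters of $w$. If $\sum_n\prod_{k=0}^n\alpha_k^w=\infty$, the algorithm of \citet{GG10} stops almost surely for every finite window. Conversely, every positive sequence $\alpha_k\uparrow1$ with $\sum_n\prod_{k=0}^n\alpha_k<\infty$ is the sequence $(\alpha_k^w)$ of such a kernel with two stationary chains.
\end{prop}

\begin{proof}
Let $s+k(s,i)$ be the starting point of the last spontaneous $w$ contained in $[s,i)$, with $k(s,i)=-1$ if there is none. Let $R(s,t)$ be the event that $U_i<\alpha_{k(s,i)}$ for all $i\in[s,t)$. On this event the algorithm started at $s$ computes $X_s^{t-1}$. For $s'<s<t$,
\[
R(s',t)\cap R(s,t)=R(s',s)\cap R(s,t),
\]
and $R(s,t)$ depends only on $U_s^{t-1}$. Thus $\{n:R(t-n,t)\text{ occurs}\}$ is a renewal set. It is almost surely infinite if $\sum_n\Prob(R(0,n))=\infty$ \citep[Chapter XIII]{Fel}.

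Put $k_i=k(0,i)$. Let $\mathbb Q$ be the law under which $U_i$, given $U_0^{i-1}$, is uniform on $[0,\alpha_{k_i})$. Then $\Prob(R(0,n))=\E_{\mathbb Q}\prod_{i=0}^{n-1}\alpha_{k_i}$. Under $\mathbb Q$ each letter $a$ is spontaneous with conditional probability at least $\alpha(a)$, so $\mathbb Q(k_i\le j)\le Ce^{-c(i-j)}$. Hence
\[
\sum_{i\ge0}\E_{\mathbb Q}\log\frac{\alpha_i}{\alpha_{k_i}}
=\sum_{j\ge-1}\log\frac{\alpha_{j+1}}{\alpha_j}\sum_{i>j}\mathbb Q(k_i\le j)\le C\log\frac1{\alpha_{-1}} .
\]
Jensen's inequality gives $\Prob(R(0,n))\ge c\prod_{i=0}^{n-1}\alpha_i$, which proves the first claim.

The converse is the classical renewal example. Take $A=\{1,2\}$ and $w=1$. If $x$ ends in exactly $r$ ones, let $P(1|x)$ be $1/2$ for $r=0$, $\alpha_{r-1}$ for $1\le r<\infty$, and $1$ for $r=\infty$. Then $\alpha_k^w=\alpha_k$. The constant chain $1$ is compatible with $P$, and so is a stationary renewal chain, since the distance between consecutive symbols $2$ has finite mean.
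\end{proof}

\subsection{With non-nullness}

To go further we must therefore assume more positivity. We must also leave the usual framework. There one iterates an \emph{update function}, that is, a map $F$ such that $F(x,U_0)$ has law $P(\cdot|x)$. One says that $F$ \emph{coalesces} if almost surely, for some $n$, the symbol at time $0$ does not depend on the past from which the iteration starts at time $-n$.

\begin{prop}\label{noupdate}
For each $\beta\in(1/2,1)$ there is a non-null kernel on $\{0,1\}$ with $\delta_k^w=O(k^{-\beta})$ for every $w$, for which no update function coalesces.
\end{prop}

\begin{proof}
For $j\ge1$ put $n_j=16^j$, $a_j=4j+3$ and $\lambda_j=\kappa n_j^{-\beta}$, with $\kappa>0$ small. Assign to each string of length $n_j$ a codeword of $2^{a_j}=8n_j$ signs, indexed by $\{0,1\}^{a_j}$, so that two codewords differ in at least a quarter of their positions. A greedy choice works, since by Hoeffding's inequality each codeword excludes a fraction at most $e^{-n_j}$ of the candidates. Let $\psi_j(x)$ be the entry of index $x_{-a_j}^{-1}$ in the codeword of $x_{-a_j-n_j}^{-a_j-1}$. Set $P(1|x)=\frac12+\sum_j\lambda_j\psi_j(x)$. This kernel has the stated rate. As $\lambda_{j+1}\le\lambda_j/4$, we have $|P(1|x)-P(1|y)|\ge\lambda_j$ whenever $\psi_j(x)\ne\psi_j(y)$.

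Run two chains with the same update function and the same ${\bf U}$, and suppose that they differ at time $t$. Cut $(t,t+n_j]$ into stretches of length $a_j+1$. At the start of each stretch, their last $n_j$ symbols have different codewords. With conditional probability at least $\frac14(1-2\kappa)^{a_j}$, the first chain then spells an index at which these codewords differ. So the stretch contains a disagreement with conditional probability at least $\frac14(1-2\kappa)^{a_j}\lambda_j$. For small $\kappa$, the probability of no disagreement in $(t,t+n_j]$ is thus at most $\exp(-cn_j^{(1-\beta)/2}/j)$.

The gaps between disagreements therefore have bounded conditional mean. Two chains that differ at time $-1$ have, on average, at least $cn-1$ disagreements in $[0,n)$. Coalescence would force the probability of a disagreement at time $n$ to tend to $0$.
\end{proof}

\section{First main result: a phase transition at the logarithmic rate}\label{first}

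\begin{theo}\label{sharp}
There is a continuous non-null kernel on eight letters such that, for every $w$,
\[
\sum_{k=0}^n(\delta_k^w)^2=O(\log n),
\]
and which has at least two stationary compatible chains. No stationary chain compatible with it is a finitary coding of ${\bf U}$.
\end{theo}

As in \citet{BK}, the kernel is a sum of levels, and each level follows the majority over a very long window. The new point is that a level does not look at the whole window. It keeps a running count, which it writes into the chain in coded form and reads back from a much shorter window.

\subsection{Definition of the kernel}

The symbol at time $t$ is $(\xi_t,\xi'_t,\zeta_t)\in\{-1,1\}^3$. Given the past, the three coordinates are independent, with respective means
\[
\sum_{j\ge1}\lambda_j\sigma_j(t),\qquad\sum_{j\ge1}\lambda_jc_j(t),\qquad0 .
\]
Here $\ell_j=2^{j-1}\ell_1$ for a large integer $\ell_1$, $\lambda_j=2^{-\ell_j}$ and $n_j=2^{12}\ell_j\lambda_j^{-2}$. The signs $\sigma_j(t)$ and $c_j(t)$ are functions of the $2n_j$ symbols before $t$. We define them by induction on $j$, and drop the index from $\ell_j,\lambda_j,n_j$.

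Let $a=9\ell$ and $S=\lambda\Z\cap[-2\lambda^{-7},2\lambda^{-7}]$. Since $|S|\le\lambda^{-9}=2^a$, we can choose distinct characters $\chi_s$, $s\in S$, of the group $\{-1,1\}^a$. Call $t$ a \emph{reset} if $\zeta_{t-6\ell}=\dots=\zeta_{t-1}=1$. A \emph{counter} is an $S$-valued sequence with $s_{u+1}=0$ if $u+1$ is a reset, and otherwise
\[
s_{u+1}=s_u+\xi_u-\sum_{i<j}\lambda_i\sigma_i(u)-\lambda\sgn s_u ,
\]
truncated at the ends of $S$. We take $\sgn0=1$. The \emph{signal} of the counter at time $u$ is $c(u)=\chi_{s_{u-a}}(\zeta_{u-a}^{u-1})$.

At time $t$, start a counter from each possible value at time $t-n$ and give it the score
\[
\sum_{u=t-n+a}^{t-1}c(u)\Big(\xi'_u-\sum_{i<j}\lambda_ic_i(u)\Big).
\]
Select a counter of highest score by a fixed rule, and put $\sigma_j(t)=\sgn s_t$ and $c_j(t)=c(t)$ for this counter. These signs depend on at most $2n_j$ symbols, as required.

\subsection{Proof of Theorem \ref{sharp}}

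For $2n_{j-1}\le k<2n_j$ we have $\delta_k^w\le C\lambda_j$. Hence for $N$ in this range,
\[
\sum_{k\le N}(\delta_k^w)^2\le C\sum_{i\le j}n_i\lambda_i^2\le C\ell_{j-1}\le C\log N .
\]

Fix $\varepsilon\in\{-1,1\}$ and $J\ge1$, and replace $\sigma_i$ by $\varepsilon$ and $c_i$ by $0$ for all $i>J$. The modified kernel is Markovian. Consider its stationary chain and put $p_j=\Prob(\sigma_j(0)\neq\varepsilon)$, so that $p_{J+1}=0$. We claim that
\begin{equation}\label{levels}
p_j\le4p_{j+1}+4\lambda_j\qquad(j\le J).
\end{equation}
Fix $j$. Resets occur infinitely often in the past, so there is a unique counter $s^*$ indexed by $\Z$. Let $c^*$ be its signal.

\emph{The counter is read correctly.} Say that an \emph{error} occurs at $t$ if $c_j=c^*$ on $[t-n+a,t)$, and some counter started at $t-n$, with $s_{t-a}\ne s^*_{t-a}$, scores at least as much as $s^*$. Fix the initial value of this counter. Two counters that meet stay together, so $s_{t-a}\ne s_{t-a}^*$ implies that they differ throughout $[t-n,t-a]$.

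If $s_{u-a}\ne s^*_{u-a}$, then $c(u)\ne c^*(u)$ with probability $1/2$ given the symbols before $u-a$. Apply the Azuma--Hoeffding inequality in each residue class modulo $a$. Outside an event of probability $ae^{-\lambda^{-2}}$, either the counters meet by time $t-a$, or the signals differ at $n/4$ or more of the scoring times. The score of $s^*$ minus that of $s$ equals
\[
\sum_u\big(c^*(u)-c(u)\big)\Big(\lambda c_j(u)+\sum_{i>j}\lambda_ic_i(u)\Big)
\]
plus a martingale whose increments each lie in an interval of length $4$. If $c_j=c^*$, each time at which the signals differ contributes at least $2(\lambda-2\lambda^2)\ge\lambda$ to the sum. The martingale is at most $-\lambda n/4$ with probability at most $e^{-\lambda^2n/128}\le\lambda^{32}$. Summing over initial values, an error at $t$ has probability at most $\lambda^{20}$.

Let $-\tau\le0$ be the last reset. We have $\Prob(\tau<\lambda^{-5})\le\lambda$ and $\Prob(\tau>\lambda^{-7})\le\lambda$. Also, an error occurs in $[-\lambda^{-7},0]$ with probability at most $\lambda$. Exclude these three events. Then $\sigma_j=\sgn s^*$ on $[-\tau,0]$ and $c_j=c^*$ on $[-\tau+a,0]$. Indeed, for $t<-\tau+n$ all the competing counters agree with $s^*$ from the reset on, and for later $t$ the claim follows by induction from the absence of errors.

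\emph{The counter has the right sign.} Its steps have size at most $2$, so no truncation takes place after the reset. Therefore
\[
s_0^*=\sum_{u=-\tau}^{-1}\sum_{i>j}\lambda_i\sigma_i(u)+\sum_{u=-\tau}^{-1}\eta_u,\qquad
\eta_u=\xi_u-\sum_{i\ge1}\lambda_i\sigma_i(u).
\]
The $\eta_u$ are martingale differences. Outside an event of probability $2\lambda^{-7}e^{-1/(32\lambda)}\le\lambda$, we have $|\sum_{u=-k}^{-1}\eta_u|\le k\lambda^2/4$ for all $k\in[\lambda^{-5},\lambda^{-7}]$. By the maximal ergodic inequality, outside an event of probability $4p_{j+1}$, the sign $\sigma_{j+1}$ differs from $\varepsilon$ on at most a quarter of every interval $[-k,0)$. Since $\lambda_{j+1}=\lambda^2$, we then get
\[
\varepsilon s_0^*\ge\tau(\lambda^2/2-2\lambda^4-\lambda^2/4)>0 .
\]
This proves \eqref{levels}.

It follows that $p_1\le\sum_j4^j\lambda_j\le1/4$ for large $\ell_1$. As $J\to\infty$ the modified kernels converge uniformly to the continuous kernel $P$. Any weak limit of their stationary laws is thus compatible with $P$, and has $\sigma_1(0)=\varepsilon$ with probability at least $3/4$. The two values of $\varepsilon$ give different chains.

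Finally, for a continuous non-null kernel on a finite alphabet, a stationary compatible chain that is a finitary coding of an i.i.d.\ sequence is the only stationary compatible chain \citep[Theorems 3 and 4]{GT}. This gives the last assertion.\qed

\section{Second main result: perfect simulation}\label{second}

\subsection{How the algorithm works}

From now on $P$ is non-null and satisfies \eqref{main}. We reveal the chain in stages, and a revealed symbol is never changed. Given all that has been revealed, the other symbols form an inhomogeneous chain that satisfies a condition of the same type, so the procedure can be repeated. Constructions by stages are standard in finitary coding; see \citet{KS} and \citet{Spi}.

Split each $U_t$ into independent uniform variables $U_t^0,U_t^1,\ldots$ Let $q(a)=\frac12\inf_xP(a|x)>0$ if $a$ occurs in $w$, and $q(a)=0$ otherwise. Using $U_t^0$, put $Y_t^0=a$ with probability $q(a)$, and $Y_t^0=\star$ with the remaining probability. Let $g_t^0(\cdot|x)$ be the point mass at $Y_t^0$ if this is a letter, and $(P(\cdot|x)-q)/(1-q(A))$ if not.

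Let $b_s$ be the largest integer $r\ge r_*$ such that $Y^0$ does not spell $w$ inside $[s+r/2,s+r)$, with $b_s=0$ if there is none. The sequence $(b_s)$ is stationary and $\Prob(b_0\ge r)\le Ce^{-cr}$. We fix $r_*\ge1$ so large that $\Prob(b_0=0)\ge1/2$.

Consider a random sequence $(Y_t,g_t)_{t\in\Z}$, where $Y_t\in A\cup\{\star\}$ and $g_t$ is a kernel. A string is \emph{admissible} if it agrees with $Y$ wherever $Y$ is a letter. For $s\le t$, let $\var(s,t)$ be the supremum of $D(g_t(\cdot|x),g_t(\cdot|y))$ over the pasts $x,y$ at time $t$ that are equal and admissible on $[s,t)$. We call $(Y,g)$ a \emph{stage of order $k$} if the following hold.
\begin{itemize}
\item[(S1)] For some $r_k<\infty$, the pair $(Y_t,g_t)$ is a function of $(U^j_{t+i}:j\le k,\ |i|\le r_k)$. This function does not depend on $t$ and takes finitely many values.
\item[(S2)] The support of $g_t(\cdot|x)$ is $\{Y_t\}$ if $Y_t\in A$, and is $A$ otherwise.
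\item[(S3)] Every chain ${\bf X}$ compatible with $P$ can be coupled with ${\bf U}^0,\ldots,{\bf U}^k$ so that, given these sequences and $X_{-\infty}^{t-1}$, the law of $X_t$ is $g_t(\cdot|X_{-\infty}^{t-1})$.
\item[(S4)] There is a deterministic nonincreasing $\delta:[0,\infty)\to[0,\infty)$ such that
\[
\var(s,t)\le\delta\big((t-s-b_s)^+\big)\quad\text{and}\quad\liminf_{r\to\infty}\frac{B(r)}{\log r}=0,
\]
where $B(r)=1+\int_0^r\delta(z)^2\,dz$.
\end{itemize}

\begin{prop}\label{refine}
The pair $(Y^0,g^0)$ is a stage of order $0$. For every stage $(Y,g)$ of order $k$ there is a stage $(Y',g')$ of order $k+1$ such that $Y'_t=Y_t$ whenever $Y_t\in A$, and
$\Prob(Y'_0=\star)\le\frac{11}{12}\Prob(Y_0=\star)$.
\end{prop}

\subsection{The algorithm}

Iterating Proposition \ref{refine} gives stages $(Y^k,g^k)$, $k\ge0$. The functions in (S1) depend only on $P$. We regard them as given, as one usually does with an update function.

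\begin{algorithm}[h]
\caption{Perfect simulation of $X_m^n$}
\begin{algorithmic}[1]
\STATE $k\leftarrow0$; sample $U_m^n$ and compute $Y^0$ on $[m,n]$
\WHILE{$Y_t^k=\star$ for some $t\in[m,n]$}
\STATE $k\leftarrow k+1$
\STATE Sample the variables among $U_{m-r_k}^{n+r_k}$ that are not yet known
\STATE Compute $Y^k$ on $[m,n]$
\ENDWHILE
\RETURN $(Y_m^k,\ldots,Y_n^k)$
\end{algorithmic}
\end{algorithm}

\subsection{Statement of the theorem}

\begin{theo}\label{sim}
Let $P$ be a non-null kernel on a countable alphabet that satisfies \eqref{main} for some string $w$. Then there is exactly one law of a chain compatible with $P$, and it is stationary. Algorithm 1 stops almost surely for every finite window, and its outputs form a finitary coding of ${\bf U}$ with this law.
\end{theo}

\begin{coro}\label{cor}
Let $A$ be finite and $\inf P>0$. The conclusions of Theorem \ref{sim} hold in each of the following cases:
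\begin{itemize}
\item[(i)] $1-\alpha_k^w=o(k^{-1/2})$;
\item[(ii)] $\sum_k(1-\alpha_k^w)^2<\infty$;
\item[(iii)] $\sum_n\prod_{k=0}^n(\alpha_k^w)^\gamma=\infty$ for some $\gamma>0$.
\end{itemize}
\end{coro}

The corollary follows from \eqref{compare}. In case (iii), note that $\alpha_k^w\to1$ and that $\sum_{k\le n}(1-\alpha_k^w)\le(2/\gamma)\log n$ for infinitely many $n$.

\section{Proof of Theorem \ref{sim}}\label{proof}

To reveal symbols in a long interval, we need a coupling of the chains started from \emph{all} pasts in which they agree at most sites. In Section \ref{two} we couple two pasts well enough to handle polynomially many by a union bound. In Section \ref{many} we show how a coupling that works for small families of pasts yields one that works for much larger families. Two applications of this step cover all pasts. Section \ref{stages} uses the resulting coupling to prove Proposition \ref{refine}, and Section \ref{finish} concludes.

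\subsection{Couplings of an interval}

In Sections 6.1--6.3 we fix a stage $(Y,g)$, and constants may depend on it. Couplings are built for each realization of the stage. Since $\delta$ is nonincreasing,
\begin{equation}\label{dyadic}
r\delta(r)^2\le B(r),\qquad\sum_{i=0}^k2^ir\,\delta(2^ir)^2\le2B(2^kr).
\end{equation}
In particular $\delta(r)\to0$.

For $I=[u,u+n)$ and a past $x$ at time $u$, let $P_I^x$ be the law of the string on $I$ generated from $x$ by the kernels $g_t$. Its support is the set of admissible strings. Suppose that $x$ and $y$ are equal and admissible on $[s,u)$, and put $\sigma^2=\sum_{t\in I}\var(s,t)^2$. Under $P_I^y$, the increment of $\log(P_I^x/P_I^y)$ at $t$ is bounded in absolute value by $\var(s,t)$ and has nonpositive conditional mean. Hoeffding's lemma gives
\begin{equation}\label{renyi}
\int(P_I^x/P_I^y)^p\,dP_I^y\le e^{p^2\sigma^2/2}\qquad(p\ge0).
\end{equation}

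Fix a constant past $o$, and let $\mathcal P$ be the countable set of pasts of the form $o\omega$. A \emph{coupling of $I$} is a family of admissible strings $\Gamma(x,W)$, $x\in\mathcal P$, where $W$ is uniform on $[0,1)$ and $\Gamma(x,W)$ has law $P_I^x$. Any joint law with these marginals can be written in this way. For $0<H\le\infty$ put
\[
d(I,H)=\inf_\Gamma\ \sup_{\mathcal X\subset\mathcal P,\ |\mathcal X|\le e^H}\ \frac1{|I|}\sum_{t\in I}\Prob\big(x\mapsto\Gamma(x,W)_t\text{ is not constant on }\mathcal X\big).
\]
Observe that $\Gamma$ is chosen before $\mathcal X$. Let $\bar d(n,H)$ be the mean of $d([0,n),H)$ over the stage. By (S1) only finitely many families $(g_t)_{t\in I}$ occur, so all our choices can be made measurably. Our goal is the following.

\begin{prop}\label{key}
$\inf_n\bar d(n,\infty)=0$.
\end{prop}

\subsection{Polynomially many pasts}\label{two}

\begin{lemma}\label{base}
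If $m\to\infty$ along powers of $2$ with $B(m)=o(\log m)$, then $\bar d(m,\frac14\log m)\to0$.
\end{lemma}

\begin{proof}
Put $m=2^k$ and $G=\lceil m^{1/8}\rceil$, and call $s$ \emph{good} if $b_s=0$. Let $l=\lfloor\sqrt G\rfloor$. The conditions with $r\le l$ in the definition of $b_s$ are independent for $s=0,l,\ldots,(l-1)l$. So $[0,G)$ has no good site with probability at most $2^{-l}+Cle^{-cl}$. We may therefore assume that any $G$ consecutive sites of $[0,m)$ include a good one.

Consider all intervals $I\subset[0,m)$ with $|I|\le2^i$ and all $x,y\in\mathcal P$. Let $\Delta_i$ be the supremum of the Wasserstein distance between $P_I^x$ and $P_I^y$, for the unnormalized Hamming metric. Let $S_i$ be the supremum of the standard deviation of a $1$-Lipschitz function under $P_I^x$. We bound each sequence in terms of the other.

Split an interval of length at most $2^{i+1}$ into consecutive intervals $I_1,I_2$ of length at most $2^i$. The conditional expectation of a $1$-Lipschitz function $F$, given the string $\omega$ on $I_1$, is within $\Delta_i$ of the $1$-Lipschitz function $\int F(\omega,\cdot)\,dP^o_{I_2}$. Decomposing the variance,
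\begin{equation}\label{Srec}
S_{i+1}^2\le S_i^2+(S_i+\Delta_i)^2\le2(S_i+\Delta_i)^2 .
\end{equation}

To bound $\Delta_i$ we use the block coupling of \citet{JOP}, keeping track of its Hamming cost. Put $\epsilon_j^2=2^j\delta(2^j)^2$ and $\chi_j=(e^{2\epsilon_j^2}-1)^{1/2}$. Suppose that $s$ is good and that two chains agree on $[s,s+2^j)$. By \eqref{renyi}, the likelihood ratio $f$ of their laws on the block $[s+2^j,s+2^{j+1})\cap I$ satisfies $\E(f-1)^2\le\chi_j^2$. This has two consequences.
\begin{itemize}
\item By Kantorovich duality and the Cauchy--Schwarz inequality, the two laws are at Wasserstein distance at most $\chi_jS_j$.
\item Their common mass $\theta=\E\min(f,1)$ is at least $(1+\chi_j)^{-2}$, because
\[
1=\theta+\E(f-1)^+\le\theta+\chi_j\Prob(f>1)^{1/2}\le(1+\chi_j)\sqrt\theta .
\]
\end{itemize}
One coupling achieves both bounds: leave the common mass in place and transport the rest optimally. By duality, this does not increase the cost.

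Now couple $P_I^x$ and $P_I^y$, with $|I|\le2^i$, by successive attempts. An attempt runs the chains independently until the next good site $s$, and couples them maximally at $s$. This costs at most $G$ and gives agreement at $s$ with probability at least $e^{-\delta(0)}$. It then couples the blocks $j=0,1,\ldots$ as above. After a disagreement at $s$ or in a block, a new attempt begins.

Put $\Pi_i=\prod_{j<i}(1+\chi_j)^2$. Each time a block of index $j$ is tried, the attempt reaches the end of $I$ with conditional probability at least $\Pi_j/\Pi_i$. So this index is tried at most $\Pi_i/\Pi_j$ times on average. Likewise there are on average at most $e^{\delta(0)}\Pi_i$ attempts. Hence
\[
\Delta_i\le\Pi_ic_i,\qquad\text{where}\quad c_i=e^{\delta(0)}G+\sum_{j<i}\chi_ja_j,\quad a_j=S_j/\Pi_j .
\]
By \eqref{Srec}, $a_{i+1}\le\sqrt2(a_i+c_i)$. Since $4+\sqrt2\le4\sqrt2$,
\[
a_{i+1}+4c_{i+1}\le\sqrt2\,(1+3\chi_i)(a_i+4c_i).
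\]
It follows that $\Delta_k\le CG\sqrt m\prod_{j<k}(1+\chi_j)^5$. We have $\log(1+\chi_j)\le2\epsilon_j+\epsilon_j^2$, and $\sum_{j<k}\epsilon_j^2\le2B(m)=o(k)$ by \eqref{dyadic}. Thus also $\sum_{j<k}\epsilon_j=o(k)$, and $\Delta_k\le m^{5/8+o(1)}$.

Finally, sample a string from $P^o_{[0,m)}$ and, conditionally on it, couple every $P^x_{[0,m)}$ to it optimally. A union bound gives $d([0,m),\frac14\log m)\le m^{1/4}\Delta_k/m\to0$.
\end{proof}

\subsection{From few pasts to many}\label{many}

We use the Poisson representation of \citet{LE}; see also \citet{CL}. Let $V^1,V^2,\ldots$ be i.i.d.\ and uniform on a cube $[0,1)^K$, and let $\tau_1<\tau_2<\cdots$ be the points of an independent Poisson process of rate $1$. For a probability density $f$ on the cube, let $\iota(f)$ be the index $l$ that minimizes $\tau_l/f(V^l)$. Then $V^{\iota(f)}$ has density $f$.

\begin{lemma}\label{poisson}
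Suppose that a countable family of densities satisfies $1/Z\le f\le Z$ for one function $Z\ge1$. Then $J=\sup_f\iota(f)$ satisfies $\E\log J\le2+4\log\|Z\|_2$.
\end{lemma}

\begin{proof}
Put $\gamma=\tau_1Z(V^1)$. A selected index $l\ge2$ satisfies $\tau_l-\tau_1\le\gamma Z(V^l)$. For $z\ge0$ we have $1+\sum_{l\ge2}l\,\Prob(\tau_l-\tau_1\le z)=1+2z+z^2/2\le(1+z)^2$. Hence $\E(J|\gamma)\le(1+\gamma)^2\|Z\|_2^2$. Apply Jensen's inequality and $\E\gamma\le\|Z\|_2$.
\end{proof}

\begin{lemma}\label{boot}
Fix $\rho\in(0,1/2)$, and let $m\to\infty$ along powers of $2$ with $B:=B(m^8)\le\log m$. Let $H>0$, $2\le H'\le\infty$ and $L=\lceil\log_2\min(H',m^4)\rceil$. There is a power of two $N\in[m,m^{12}]$ such that
\[
\bar d(N,H')\le\bar d(m,H)+2\rho+C\,\frac{B+L^2}H+o(1).
\]
The constant $C$ and the term $o(1)$ may depend on $\rho$, but not on $H$ or $H'$.
\end{lemma}

\begin{proof}
Choose a power of two $M\in[m^3,m^4]$ such that the numbers $\sigma_j^2=M\delta(2^{j-2}M)^2$, $1\le j\le L+1$, satisfy
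\begin{equation}\label{choice}
\sum_{j=1}^{L+1}2^j\sigma_j^2\le8(L+1).
\end{equation}
This is possible because, by \eqref{dyadic}, the left side averages at most $8(L+1)B/\log_2m$ over these values of $M$. Put $T=m^8$ and $N=TM$, and cut $[0,N)$ into $T$ \emph{blocks} of length $M$. We assume that $b_s\le\rho M/2$ for all $s\in[0,N)$, which fails with probability $o(1)$. We construct a coupling of each block and apply these couplings in succession, with independent randomness.

\emph{Step 1: the coupling of a block.} Cut the block $I=[u,u+M)$ into $K=M/m$ \emph{cells} $I_1,\ldots,I_K$ of length $m$. Let $\Gamma_i$ be a coupling of $I_i$ that attains $d(I_i,H)$ up to $1/m$. For $z\in[0,1)^K$ define $\Psi(z)=\omega_1\cdots\omega_K$ by
\[
\omega_i=\Gamma_i(o\omega_1\cdots\omega_{i-1},z_i),\qquad\text{and put}\qquad
r_i^x(z)=\frac{P_{I_i}^{x\omega_1\cdots\omega_{i-1}}(\omega_i)}{P_{I_i}^{o\omega_1\cdots\omega_{i-1}}(\omega_i)} .
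\]
The function $r_i^x$ depends only on $z_1,\ldots,z_i$ and is a probability density in $z_i$. If the coordinates of $z$ have these conditional densities, then $\Psi(z)$ has law $P_I^x$. Thus the past acts only through the law of $z$.

Call a cell \emph{initial} if it starts before $u+\rho M$. For the other cells,
\[
|\log r_i^x|\le m\delta(\rho M/2)\le m\sqrt{2B/(\rho M)}\to0 .
\]
For large $m$ we may thus assume that $|r_i^x-1|\le\rho/2$ there. Put $\varphi_i^x=r_i^x$ for initial cells, and $\varphi_i^x=1+(r_i^x-1)/\rho\in[\frac12,\frac32]$ for the others.

\emph{Flag} all the initial cells, and flag each other cell independently with probability $\rho$. Let $W_1,\ldots,W_K$ be independent uniform variables. For $v\in[0,1)^K$ let $z_i(v)=v_i$ if cell $i$ is flagged, and $z_i(v)=W_i$ if not. Given the flags and the $W_i$,
\[
f^x(v)=\prod_{i\text{ flagged}}\varphi_i^x(z(v))
\]
is a probability density, and $f^o=1$. Let $V$ have this conditional density. The flag of cell $i$ and $W_i$ are independent of $z_1(V),\ldots,z_{i-1}(V)$. So $z_i(V)$ has conditional density $r_i^x$; for a non-initial cell this is the identity $(1-\rho)+\rho\varphi_i^x=r_i^x$. With one independent Poisson representation for all $x$, we conclude that
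\[
x\longmapsto\Psi\big(z(V^{\iota(f^x)})\big)
\]
is a coupling of $I$. Its output depends on $x$ only through the integer $\iota(f^x)$.

\emph{Step 2: moments of the densities.} Fix the flags and the $W_i$. Let $x,y$ be equal and admissible on $[s,u)$, and let $\sigma^2\ge\sum_{t\in I}\var(s,t)^2$. We claim that
\begin{equation}\label{moment}
\int(f^x/f^y)^pf^y\,dv\le e^{Cp^2\sigma^2}\qquad(p\ge0).
\end{equation}
Integrate from the last coordinate to the first. It suffices to prove the same bound for each factor $\varphi_i$, with the earlier coordinates fixed and with $\kappa^2=\sum_{t\in I_i}\var(s,t)^2$ in place of $\sigma^2$. For an initial cell this is \eqref{renyi}.

For another cell, put $\zeta=\log(\varphi_i^x/\varphi_i^y)$. We have $|\zeta|\le(3/\rho)|\log(r_i^x/r_i^y)|$ and $\varphi_i^y\le3\min(r_i^x,r_i^y)$. Apply \eqref{renyi} to $(x,y)$ and to $(y,x)$. Under $\varphi_i^y\,dv_i$ this gives $\Prob(|\zeta|>3\kappa a/\rho)\le6e^{-a^2/2}$ for $a>0$, while $\E\zeta\le0$ by Jensen's inequality. Such a tail bound implies $\E e^{p(\zeta-\E\zeta)}\le e^{Cp^2\kappa^2}$ \citep[Proposition 2.5.2 and Lemma 2.6.8]{Ver}. This proves \eqref{moment}.

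For arbitrary $x,y$ we may take $s=u$, and then $\sigma^2$ equal to
\[
\sigma_0^2:=\delta(0)^2(b_u+1)+B .
\]
Write $dv=(f^o/f^y)f^y\,dv$. The Cauchy--Schwarz inequality and \eqref{moment} give
\begin{equation}\label{moment2}
\int(f^x/f^y)^p\,dv\le\exp(Cp^2\sigma^2+C\sigma_0^2).
\end{equation}

\emph{Step 3: few indices are used.} Start at time $0$ from $\mathcal X\subset\mathcal P$ with $|\mathcal X|\le e^{H'}$. Let $\mathcal X_t$ be the set of pasts obtained at the start of block number $t$, where $1\le t\le T$. Let $J_t$ be the largest index that they select in this block, and put $h_t=\E\log J_t$, the stage being fixed. They produce at most $J_t$ different strings on the block. Since $|\log f^x|\le CM$, Lemma \ref{poisson} gives $h_t\le CM$.

For $t>2^L$ we do better by chaining. Condition on the earlier blocks, and on the flags and the $W_i$ of block $t$. For $x\in\mathcal X_t$ and $0\le j\le L$, let $x^{(j)}$ be $o$ followed by the last $2^j$ blocks of $x$. Put $x^{(-1)}=o$ and $x^{(L+1)}=x$. For $0\le j\le L+1$ define
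\[
Z_j=\sup_{x\in\mathcal X_t}\exp\big|\log f^{x^{(j)}}-\log f^{x^{(j-1)}}\big| .
\]
Lemma \ref{poisson} applies with $Z=\prod_jZ_j$. Take $p_0=16$ and $p_j=16(L+1)2^j$ for $j\ge1$. Since $\sum_j1/p_j\le1/2$, H\"older's inequality gives $\|Z\|_2\le\prod_j\|Z_j\|_{p_j}$.

For $j\ge1$, the pasts $x^{(j)}$ and $x^{(j-1)}$ share their last $2^{j-1}$ blocks, which are admissible. So \eqref{moment2} holds for this pair, in both orders, with $\sigma=\sigma_j$. The same is true for $j=0$. If there are at most $e^{E_j}$ such pairs, then bounding the supremum by a sum gives
\begin{equation}\label{link}
\log\|Z_j\|_{p_j}\le\frac{E_j+C\sigma_0^2}{p_j}+Cp_j\sigma_j^2 .
\end{equation}
For $j\le L$ we can take $E_j=\sum_{i=1}^{2^j}\log J_{t-i}$. For $j=L+1$ there are two cases. If $H'\le m^4$, we take $E_{L+1}=H'\le2^L$. Otherwise $2^L=m^4\ge M$, and instead of \eqref{link} we use the pointwise bound
\[
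\log Z_{L+1}\le(3/\rho)M\delta(2^{L-1}M)\le C\sqrt B .
\]
Adding these estimates and using \eqref{choice}, we obtain
\[
h_t\le\sum_{j=0}^L\frac4{p_j}\sum_{i=1}^{2^j}h_{t-i}+C(\sigma_0^2+L^2)\qquad(t>2^L),
\]
where $\sigma_0$ refers to block $t$. Now $\sum_{j=0}^L4\cdot2^j/p_j\le1/2$, and the first $2^L$ blocks contribute at most $C2^LM\le CT$ to $\sum_th_t$. Summing over $t$ yields
\begin{equation}\label{entropy}
\frac1T\sum_{t=1}^Th_t\le C\Big(B+L^2+\frac1T\sum_{t=1}^Tb_{(t-1)M}\Big).
\end{equation}

\emph{Step 4: the first indices give nearly the same string.} Outside an event of probability $h_t/H$, all the outputs in block $t$ are among the strings $\Psi(z(V^l))$, $l\le e^H$. On an unflagged cell $I_i$, these strings equal $\Gamma_i(x_l,W_i)$. The pasts $x_l$ depend only on the $V^l$, and on the flags and variables $W$ of the earlier cells. They are therefore independent of $W_i$ and of the flag of cell $i$. By the choice of $\Gamma_i$, the strings disagree on an expected fraction at most $d(I_i,H)+1/m$ of an unflagged cell. The expected fraction of flagged cells is at most $2\rho+1/K$.

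Average over the blocks and use \eqref{entropy}. The resulting bound does not depend on $\mathcal X$, and neither does the coupling. Taking the mean over the stage proves the lemma, since $\E b_0<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By (S4) and the monotonicity of $B$, there are powers of two $m\to\infty$ with $B(m^{96})=o(\log m)$. Fix $\rho$, and apply Lemma \ref{boot} with $H=\frac14\log m$ and $H'=(\log m)^3$. Here $L=O(\log\log m)$. By Lemma \ref{base} we get $m'\in[m,m^{12}]$ with $\bar d(m',(\log m)^3)\le2\rho+o(1)$.

Apply Lemma \ref{boot} again, with $m'$ in place of $m$, $H=(\log m)^3$ and $H'=\infty$. Now $B((m')^8)=o(\log m)$ and $L=O(\log m)$. We get $N$ with $\bar d(N,\infty)\le4\rho+o(1)$, and $\rho$ is arbitrary.
\end{proof}

\subsection{Construction of the stages}\label{stages}

Property (S3) comes from the following observation.

\begin{lemma}\label{split}
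Let ${\bf X}$ have conditional laws $g_t$, and consider a family of disjoint finite intervals. Suppose that for each of them $P_I^x=\sum_yq_I(y)Q_I^x(\cdot|y)$ for almost every past $x$, where the probability $q_I$ does not depend on $x$. Then ${\bf X}$ can be coupled with independent labels $y_I$ of laws $q_I$ as follows. Given all the labels and the past $x$ before $I$, the string $X_I$ has law $Q_I^x(\cdot|y_I)$. Outside the intervals, the conditional laws remain $g_t$.
\end{lemma}

\begin{proof}
Given ${\bf X}$, draw the labels independently, with probabilities $q_I(y)Q_I^x(X_I|y)/P_I^x(X_I)$. Given the symbols and labels before $I$, the pair $(y_I,X_I)$ has law $q_I(y)Q_I^x(\omega|y)$. So each label is independent of all the symbols and labels before its interval. Hence the labels are independent, and conditioning on later labels changes none of the conditional laws.
\end{proof}

\begin{proof}[Proof of Proposition \ref{refine}]
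For $(Y^0,g^0)$, properties (S1) and (S2) are clear, and (S3) is Lemma \ref{split} for single sites. As $q\le P(\cdot|x)/2$, subtracting $q$ multiplies the distances $D$ by at most $2$. If $t-s-b_s\ge r_*$, every admissible string on $[s,t)$ contains $w$ in its second half. Thus (S4) holds with $\delta(r)=2\Lambda$ for $r<r_*$ and $\delta(r)=2\delta^w_{\lfloor r/2\rfloor}$ for $r\ge r_*$.

Now let $(Y,g)$ be a stage of order $k$. We may assume that $p=\Prob(Y_0=\star)>0$. Put $\eta=p/48$, and choose $n$ with $\bar d(n,\infty)<\eta$. Call $I=[u,u+n)$ \emph{usable} if $\sum_{t\in I}\var(u-R,t)\le\log(5/4)$. By (S4) we can fix $R$ so that this has probability at least $1-\eta$.

\emph{A decomposition on a usable interval.} Choose a coupling $\Gamma$ of $I$ that attains $d(I,\infty)$ up to $\eta$. Its \emph{pattern} is the string that shows the common value of $\Gamma(x,W)_t$, $x\in\mathcal P$, where there is one, and $\star$ elsewhere. The pattern contains the letters of $Y$ on $I$. Let $q_0$ be its law, and let $\mathcal Y$ be a finite set of atoms with $q_0(\mathcal Y)\ge1-\eta$. For $y\in\mathcal Y$, let $\pi_y$ be $P_I^o$ conditioned to agree with the letters of $y$.

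For a past $x$ admissible on $[u-R,u)$, let $\bar x=o\,x_{u-R}^{u-1}$. Then $P_I^{\bar x}\le\frac54P_I^x$. For $y\in\mathcal Y$ put
\[
q_I(y)=\tfrac12q_0(y),\qquad
Q_I^x(\cdot|y)=(1-\kappa)\,\Prob\big(\Gamma(\bar x,W)\in\cdot\mid\text{pattern }y\big)+\kappa\pi_y .
\]
Since $\pi_y\le CP_I^x$ uniformly in $x$ and $y$, we can choose $\kappa>0$ so that
\[
\nu^{\bar x}:=\sum_{y\in\mathcal Y}q_I(y)Q_I^x(\cdot|y)\le\tfrac12P_I^{\bar x}+\tfrac18P_I^x\le\tfrac34P_I^x .
\]
Add a label $\partial$, with $q_I(\partial)=1-q_I(\mathcal Y)$ and $Q_I^x(\cdot|\partial)=(P_I^x-\nu^{\bar x})/q_I(\partial)$. This is a decomposition as in Lemma \ref{split}, and it has two further properties.
\begin{itemize}
\item[(a)] Uniformly in $x$, the law $Q_I^x(\cdot|y)$ lies between two positive multiples of $\pi_y$, where $\pi_\partial=P_I^o$.
\item[(b)] Let $x,x'$ be equal and admissible on $[s,u)$, with $s\le u-R$. For every label $y$,
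\[
D\big(Q_I^x(\cdot|y),Q_I^{x'}(\cdot|y)\big)\le4\sum_{t\in I}\var(s,t).
\]
\end{itemize}
The upper bound in (a) comes from $q_I(y)Q_I^x(\cdot|y)\le P_I^x$. In (b) the distance is zero for $y\in\mathcal Y$. For $y=\partial$, the same measure, which is at most $\frac34\min(P_I^x,P_I^{x'})$, is subtracted from both laws.

\emph{The new stage.} Using ${\bf U}^{k+1}$, mark each site independently with probability $1/n$. Select the interval $[u,u+n)$ if $u$ is marked and no site of $(u-n,u)$ is. The selected intervals are disjoint. For each of them toss a fair coin, and if it is usable draw a pattern $y$ from $q_0$, using further independent variables obtained from $U_u^{k+1}$. The label of a usable interval is $y$ if the coin shows heads and $y\in\mathcal Y$, and is $\partial$ otherwise.

Let $Y'$ equal $y$ on the intervals with a label $y\in\mathcal Y$, and equal $Y$ elsewhere. On a labelled interval, let $g_t'$ be the successive conditional laws of $Q_I^x(\cdot|y_I)$. To define them for every past, we first overwrite the past with the letters of $Y$ on $[u-R,u)$ and with those of $Y'$ on $[u,t)$. Elsewhere let $g_t'=g_t$.

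All our choices depend only on $(Y,g)$ on $[u-R,u+n)$, which has finitely many values. This gives (S1), and makes the constants in (a) uniform. Property (a) then gives (S2) and a deterministic bound on the new variations $\var'$. Lemma \ref{split}, applied given ${\bf U}^0,\ldots,{\bf U}^k$ and the marks, couples ${\bf X}$ with the labels. We obtain (S3) by drawing ${\bf U}^{k+1}$, independently of ${\bf X}$, from its conditional law given these sequences, the marks and the labels.

If $r=t-s-b_s\ge R+n$, then (b) gives $\var'(s,t)\le8n\,\delta(r-n)$, since conditioning at most doubles $D$. So (S4) holds with $\delta'(r)=8n\,\delta(r-n)$ for $r\ge R+n$, and $\delta'$ equal to a large constant on $[0,R+n)$.

Finally, let $F$ be the event that $0$ lies in a selected interval whose coin shows heads. It is independent of $(Y,g)$, and $\Prob(F)=\frac12(1-1/n)^{n-1}>1/6$. Given $F$, the position of $0$ in its interval is uniform. Then $Y_0'=\star$ only if the interval is not usable, or the pattern is outside $\mathcal Y$, or the pattern has a $\star$ at $0$. These events have probabilities at most $\eta$, $\eta$ and $2\eta$. Hence $\Prob(Y'_0=\star)\le\frac56p+4\eta=\frac{11}{12}p$.
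\end{proof}

\subsection{End of the proof of Theorem \ref{sim}}\label{finish}

By Proposition \ref{refine}, $\Prob(Y_0^k=\star)\le(11/12)^k$. So Algorithm 1 stops almost surely, and $Y_t^\infty=\lim_kY_t^k$ is a finitary coding of ${\bf U}$.

Let ${\bf X}$ be compatible with $P$. By (S2) and (S3), it can be coupled with $Y^k$ so that the two agree wherever $Y^k$ is a letter. On a finite window $I$, the laws of ${\bf X}$ and $Y^\infty$ are thus within $2|I|(11/12)^k$ in total variation, for every $k$. Hence ${\bf X}$ has the law of $Y^\infty$.

It remains to see that a compatible chain exists. Run $P$ from the past $o$, and let $\mu_n$ be the average of the laws of the first $n$ shifts of this process. The $\mu_n$ are tight, because $P(\cdot|x)\le e^\Lambda P(\cdot|o)$. Any limit $\mu$ is stationary. From any past, the next $r$ symbols avoid $w$ with probability at most $Ce^{-cr}$, so $\mu$-almost every past contains $w$. Since \eqref{main} implies $\delta_k^w\to0$, the kernel is continuous at such pasts. For each cylinder $E$ of pasts, the identity $\mu_n(E\cap\{X_0=a\})=\int_EP(a|\cdot)\,d\mu_n$ therefore passes to the limit. Thus $\mu$ is compatible with $P$.\qed

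\section{Conclusion}

\citet{GG10} asked whether the summability of $1-\alpha_k^w$ could be weakened. Under their positivity assumption, Proposition \ref{berbee} gives the exact condition on the rate. It removes the constant factor in front of $1-\alpha_k^w$ in the corresponding criterion of \citet{GG13}. For non-null kernels, Theorems \ref{sharp} and \ref{sim} place the threshold at logarithmic growth of $\sum_{k\le n}(\delta_k^w)^2$.

To our knowledge both theorems are new already for continuous kernels. Corollary \ref{cor} covers the three explicit conditions under which \citet{JOP} obtain uniqueness and the Bernoulli property, and gives a finitary coding under each of them. The kernel of Theorem \ref{sharp} has rate $O(\sqrt{(\log k)/k})$. This lies in all the spaces $\ell^p$, $p>2$, at once, whereas \citet{BHS} give one kernel for each $p$.

Some questions remain. Our coding is two-sided and we have no useful bound on its radius, so the algorithm is not a practical one. Proposition \ref{noupdate} excludes update functions, but is there a finitary coding under \eqref{main} in which $X_0$ depends only on $U_{-\infty}^0$? Also, \citet{BCJO} prove uniqueness for continuous positive kernels on a finite alphabet when the variations of $\log P$ are eventually at most $c/\sqrt k$ with $c<2$. Each of our stages multiplies the rate by a constant, so our proof does not reach any $c>0$. Is the chain still a finitary coding when $c$ is small?

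\end{document}
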